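\documentclass[reqno,10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
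\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Instability of the Hartmann layer]{Order one instability of the two-dimensional Hartmann layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hartmann layer for the 2D incompressible MHD system with $\mathrm{Re}\sim\mathrm{Ha}^2\to\infty$, at a fixed magnetic Prandtl number less than one and with a weak tangential magnetic field on the wall. We prove that a force smaller than any power of the viscosity, in any Sobolev norm, can move the velocity away from the Hartmann profile in any given short time by an amount independent of the viscosity. Thus the boundary layer ansatz fails at the leading order in $L^\infty$, although the profile is monotone and strictly concave and the tangential field does not vanish. The mechanism is a viscous wave of Tollmien-Schlichting type with two Alfv\'en resonances. A relay of such waves, all of vanishing amplitude, carries momentum from the interior of the layer to the wall.
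\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A laminar boundary layer without inflection point loses its stability through slowly growing viscous waves. Their linear theory is well understood. It is much less clear whether they can change the layer by an amount that survives in the high Reynolds number limit, because they become nonlinear while they are still small. In this paper we show that this happens for the Hartmann layer. We consider the 2D incompressible MHD system
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\pa_t\vec U+\vec U\cdot\nabla\vec U+\nabla P-\vep\Delta\vec U=\vec H\cdot\nabla\vec H+\vec f,\\
&\pa_t\vec H-\mathrm{curl}(\vec U\times\vec H)-\ka\vep\Delta\vec H=\vec 0,\\
&\mathrm{div}\,\vec U=\mathrm{div}\,\vec H=0,\qquad (x,y)\in\T\times\R_+,
\end{aligned}\right.
\end{equation}
where $P$ is the total pressure, $\vep=\mathrm{Re}^{-1}$, and $\ka^{-1}$ is the magnetic Prandtl number. Put $m=\ka^{-1/2}$. For $\vec f=\vec 0$ and any constant $h_0$, the Hartmann layer
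\begin{equation}\label{ha}
\begin{gathered}
\vec U_s=\Big(U_s\big(\tfrac{y}{\sqrt\vep}\big),0\Big),\qquad
\vec H_s=\Big(H_s\big(\tfrac{y}{\sqrt\vep}\big),\sqrt{\ka\vep}\Big),\\
U_s(Y)=1-e^{-Y},\qquad H_s=h_0+mU_s,
\end{gathered}
\end{equation}
is a steady solution with Hartmann number $\vep^{-1/2}$. The wall is rigid and perfectly conducting:
\begin{equation}\label{bd}
\vec U=\vec 0,\qquad \pa_y(H_1-H_{s,1})=H_2-H_{s,2}=0\qquad\text{on }\{y=0\}.
\end{equation}

For the 2D Navier-Stokes equations, what is known about the nonlinear instability of a shear layer depends on its source.
\begin{itemize}
\item[(a)] If the profile is unstable for the Euler equations, Grenier \cite{G} proved that perturbations of size $\vep^N$ reach the size $\vep^{1/4}$. Grenier and Nguyen \cite{GN1} reached order one in $L^\infty$, allowing a force of size $\vep^N$.
\item[(b)] If the profile is concave, the growing modes are the Tollmien-Schlichting waves constructed by Grenier, Guo and Nguyen \cite{GGN}, see also \cite{CWZ}, and the layer is stable in a Gevrey class \cite{GMM}. With a force of size $\vep^N$, the amplitude $\vep^{1/4+}$ was reached in \cite{GN2}, and $\vep^{1/8+}$ by Bian and Grenier \cite{BG}. The amplitude $\vep^{1/8}$ is the one at which the nonlinear terms compete with the linear growth.
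\end{itemize}

Back to MHD, the reduced boundary layer model derived in \cite{GP} contains a magnetic damping, and the Hartmann layer is stable for it in the analytic class \cite{XY}. For the full system, Liu, Yang and Zhang \cite{LYZ} proved that \eqref{ha} is linearly unstable when $\ka=\vep^{-1/2}$ and $h_0=O(m)$, as a first step toward the transition to turbulence. In their regime the tangential field is too weak to affect the wave. We keep the fluid, that is $\ka$, fixed as $\vep\to0$. Our main result is the following.

\begin{theorem}\label{thm}
There is an absolute constant $h_*\in(0,\frac12)$ such that the following holds. Let $\ka>1$ and $0<h_0<h_*(1-m)$, and put
\[
\rho=\frac{1-m}{1-m-2h_0}.
\]
There exist $c_0,T_0>0$ such that for any $T\in(0,T_0]$, any $N,s\in\mathbb N$ and all sufficiently small $\vep$, there is a smooth force with
\[
\sup_{0\le t\le T}\|\vec f(t)\|_{H^s}\le\vep^N
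\]
for which the solution of \eqref{mhd}, \eqref{bd} with initial data $(\vec U_s,\vec H_s)$ satisfies
\begin{equation}\label{main}
U_1\big(T,x,\sqrt\vep\log\rho\big)\le U_s(\log\rho)-c_0T\qquad\text{for all }x\in\T.
\end{equation}
In particular $\|\vec U(T)-\vec U_s\|_{L^\infty}\ge c_0T$, with $c_0$ independent of $\vep$, $N$ and $s$.
\end{theorem}

\begin{remark}
To our knowledge, this is the first order one instability in $L^\infty$ for a given strictly concave layer in two-dimensional incompressible flow. By \eqref{main}, it is the mean profile that changes, at the scale of the layer itself.
\end{remark}

\begin{remark}
Here $H_s\ge h_0>0$. In the absence of a transverse field, this non-degeneracy makes the MHD boundary layer equations well posed in Sobolev spaces \cite{LXY1}, and it justifies the Prandtl ansatz for data without an initial layer \cite{LXY2}. Theorem \ref{thm} shows that it does not protect a fully developed Hartmann layer.
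\end{remark}

\begin{remark}
As in \cite{GN1,BG}, a small force is used, and we do not treat $\vec f=\vec 0$. The proof does not cover the regime $\ka=\vep^{-1/2}$ of \cite{LYZ}, nor the Navier-Stokes equations. The waves that we use owe their growth to the no-slip condition, see \eqref{imlim}. No information on the rest of the spectrum, viscous or ideal, is needed or claimed.
\end{remark}

{\bf Strategy and novelty:} Let $\nu=\sqrt\vep$, and measure lengths in units of $\nu$.
\begin{itemize}
\item {\it A wave with two resonances.} A wave travelling at the Alfv\'en speed $h_0$ of the wall resonates with $U_s+H_s$ at $Y=0$ and with $U_s-H_s$ at $Y=\log\rho$. Both resonant layers have thickness $d\approx\nu^{1/3}$. We show that there is a neutral wave of this kind with wave number $k_*\sim\Lambda^{-1}$, where $\Lambda=\log(1/d)$. If its pressure has size $d^{3/2}\sqrt E$, it exerts a force $-CE\delta_{\log\rho}$ in the heat equation for the mean velocity. So a wave with velocity $O(d^{1/2})$ changes the layer at order one, provided that it lasts for a time of order one.
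\item {\it A relay of waves.} A single wave does not suffice. The kink which it creates in the mean flow detunes it. For $k=k_*-j\alpha$, with a small step $\alpha$, its intensity obeys to the leading order
\begin{equation}\label{model}
d^2\frac{\dot E}{E}=\sigma j-K\int_{d^2}^\infty E(t-s)\frac{ds}{s},\qquad \sigma\sim\alpha\Lambda^2,\quad K>0 .
\end{equation}
The growth rate $\sigma j$ has to stay bounded, so $E$ saturates at $O(\Lambda^{-1})$. However, the detuning that makes the wave $j$ neutral leaves the wave $j+1$ slightly unstable. That wave takes over and extinguishes its predecessor. We let this happen about $\Lambda/\sigma$ times.
\item {\it The nonlinear problem.} We use the magnetic field lines as coordinates. The interaction of two Alfv\'en waves of the same family then disappears, and all the nonlinear terms except the coupling with the mean flow gain a power of $d$. The relay, the mean flow and all the harmonics are obtained from one contraction.
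\end{itemize}

Several ingredients come from earlier work. The stability of parallel flows with a longitudinal field at large magnetic Reynolds number was studied by Velikhov \cite{V}, and instabilities involving two Alfv\'en critical levels appear in \cite{WGM}. The weak nonlinearity of an Alfv\'en resonance and the kink that it produces were found by formal asymptotics in \cite{CBR,CB}. That a small neutral wave can sustain an order one mean flow is the principle of the three-dimensional vortex/wave theory of Hall and Smith \cite{HS}, extended to Alfv\'en waves by Deguchi \cite{De}. The magnetic potential is used as a coordinate in \cite{LXY1}. Smoothing the terms which lose derivatives is a familiar device from the Nash-Moser method.

The rest of the paper is organized as follows. Section 2 introduces the coordinates and estimates the mean flow. Section 3 constructs the neutral wave and computes its feedback. Section 4 constructs the relay, and Section 5 completes the proof of Theorem \ref{thm}. Two auxiliary lemmas are given in the Appendices.

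{\bf Notations:} We fix, in this order, a small absolute constant $\omega$ and $\gamma=\omega/10$; small constants $\delta,\theta,T_0\le\omega/100$ depending on $\ka,h_0$; and large integers $M,J$ depending on $N,s$. Then $\nu\to0$. We write $\iota=\delta+\theta+T_0^{1/2}$. The parameters $d,\sigma,\alpha$ will be defined in Sections 3 and 4. They satisfy
\begin{equation}\label{par}
\Lambda=\log\frac1d,\quad \nu\sim\frac{d^3}{\Lambda},\quad \tau:=\frac{d^2}{\sigma},\quad \sigma\sim\delta\Lambda\tau^\omega,\quad \alpha\sim\frac{\sigma}{\Lambda^2}.
\end{equation}
Thus $\sigma$ and $\alpha$ are of size $d^{2\omega/(1+\omega)+o(1)}$, and $\tau^{\gamma}=\sigma^{1/10+o(1)}$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $\ka,h_0,\omega$. Those in $\lesssim_M$ and $O_M(\cdot)$ may also depend on $M,J$. We write $a\lessapprox b$ if $a\lesssim_M\alpha^{-C}b$ with an absolute exponent $C$, and we take $\omega$ so small that all these losses are below $d^{-1/100}$. A quantity is {\it negligible} if it is $O(d^{N'})$, where $N'$ can be made arbitrarily large by the choice of $M,J$. The mean in $x$ is $\bar f$, and $\tilde f=f-\bar f$. The complex conjugate is $f^\dagger$, and $\|\cdot\|_p$ is the norm of $L^p(\R_+)$.

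\section{Estimation on mean flow}

\subsection{Field line coordinates}
Let $(X,Y)=(x,y)/\nu$, $\beta=\sqrt\ka$, $\vec U=(u,v)$ and $\vec H=(h,g+\nu\beta)$, where $(h,g)=(\psi_Y,-\psi_X)$. With $D_t=\nu\pa_t+u\pa_X+v\pa_Y$, the unforced system reads
\begin{equation}\label{eul}
\begin{aligned}
&D_t(u,v)-(h\pa_X+g\pa_Y)(h,g)+\nabla P=\nu\Delta(u,v)+\nu\beta\pa_Y(h,g),\\
&D_t\psi=\nu\CJ,\qquad \CJ=\ka\Delta\psi+\beta(u-1),\qquad u_X+v_Y=0,
\end{aligned}
\end{equation}
with $u=v=\psi=0$ on the wall. We take $q=\psi$ as the vertical coordinate. Until Section 5, $x$ denotes $X-\nu^{-1}\int_0^tc$, for a speed $c(t)$ to be chosen. If $Y=\eta(t,x,q)$, then $\eta_q=1/h$, $g=h\eta_x$ and
\[
\pa_Y=h\pa_q,\quad \pa_X=\sX:=\pa_x-g\pa_q,\quad h\pa_X+g\pa_Y=h\pa_x,\quad D_t=\nu\pa_t+(u-c)\pa_x+\nu\CJ\pa_q .
\]
Hence $\CJ=\ka(hh_q-\sX g)+\beta(u-1)$, and \eqref{eul} becomes
\begin{align}
&\nu u_t+(u-c)u_x-hh_x+P_x=\eta_x\mathcal V+\nu\big[(h^2u_q)_q-(1+\ka)hh_qu_q\big]\notag\\
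&\hspace{3.4cm}+\nu\big[\beta hh_q-\beta(u-1)u_q+\sX^2u+\ka u_q\sX g\big],\label{S1}\\
&\nu h_t+(u-c)h_x-hu_x=\nu h^2(\CJ/h)_q,\label{S2}\\
&hP_q=\mathcal V:=hg_x-(u-c)v_x-\nu\big[v_t+\CJ v_q-\sX^2v-h(hv_q)_q-\beta hg_q\big].\label{S3}
\end{align}
Here \eqref{S2} expresses the incompressibility, given that $v=D_t\eta$. On the wall $u=\CJ=\eta=0$. Dividing \eqref{S2} by $h^2$ and integrating, we get for $\phi=\int_0^qu/h$ that
\begin{equation}\label{kin}
\nu\eta_t+(\phi-c\eta)_x+\nu\CJ/h=0 .
\end{equation}
In particular $\eta_t+\CJ/h$ has mean zero. We regard \eqref{S1}--\eqref{S3} as a system for $Z=(u,h)$ and $\tilde P$, in which we substitute
\begin{equation}\label{subst}
\tilde\eta=-\int_q^\infty\widetilde{1/h},\qquad v=(u-c)\eta_x+\nu\big(\tilde\eta_t+\widetilde{\CJ/h}\big),\qquad v_q=-\sX u/h.
\end{equation}
The last formula is used whenever $v$ is differentiated in $q$. The condition $\tilde\eta|_{q=0}=0$ has then to be imposed separately.

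The equations are understood weakly. By convention $\la f',\varphi\ra=-\int_0^\infty f\varphi'$, and a test pair $\varphi=(\varphi_1,\varphi_2)$ for \eqref{S1}, \eqref{S2} only satisfies $\varphi_1(0)=0$. This encodes $\CJ|_{q=0}=0$.

\subsection{Norms in time}
We work for $t\le T$. Let $\chi(t)$ be a smooth non-decreasing function of $t/\tau$, equal to $0$ for $t\le0$ and to $1$ for $t\ge\tau$. Put
\[
\tau_1=\tau d^{\theta},\qquad\tau_2=\tau d^{2\theta},\qquad t_-=\Lambda^2\tau,\qquad \chi_0(t)=\chi\big(2(t+t_-)/\Lambda^2\big).
\]
Let $\la t\ra=\tau+|t|$, and let $\mathsf e(t)=\la t\ra^\omega$ for $t\ge0$ and $\mathsf e(t)=\tau^{\omega+2}\la t\ra^{-2}$ for $t\le0$. For $f$ with values in a Banach space $B$ and an interval $I$, set
\[
\|f\|_I=\sum_{j=0}^J\frac{\tau_1^j}{j!}\Big(\sup_I\|\pa_t^jf\|_B+|I|^\gamma[\pa_t^jf]_{\gamma,I}\Big),
\]
where $[\cdot]_{\gamma,I}$ is the H\"older seminorm. With $I(t)=[t-\la t\ra/4,t]$, define
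\[
\|f\|_{\rm s}=\sup_{t\le T}\|f\|_{[t-\tau,t]},\qquad
\|f\|_{\rm l}=\sup_{-t_-\le t\le T}\|f\|_{I(t)},\qquad
\|f\|_{\E}=\sup_{t\le T}\frac{\|f\|_{I(t)}}{\mathsf e(t)}.
\]
Functions in $\E=\E(B)$ are required to vanish for $t\le-t_-$. We use the following facts.

(T1) The norm $\|\cdot\|_I$ is submultiplicative. So a map which is holomorphic and bounded on a ball of $B$ acts, through its power series, as a bounded holomorphic map on a ball of comparable radius for $\|\cdot\|_I$. The constants do not depend on $J$.

(T2) From the definitions,
\begin{gather*}
\|fg\|_\E\le\|f\|_\E\|g\|_{\rm l},\qquad \|f\|_{\rm s}+\|f\|_{\rm l}\lesssim\|f\|_\E,\\
\|f\|_{\rm l}\lesssim\tau^{-\gamma}\|f\|_{\rm s},\qquad \|\chi_0f\|_\E\lesssim\Lambda^5\tau^{-\omega}\|f\|_{\rm s}.
\end{gather*}
The factor $\Lambda^5$ can be dropped if $f=0$ for $t\le0$. By interpolation we also have $\|f-f(t)\|_{[t-2\tau,t]}\lesssim_M\tau^\gamma\|f\|_\E$.

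(T3) Summing over dyadic intervals, and using $\gamma<\omega$, we find
\[
\|f\|_\E\sim\sup_{t\le T}\frac{\la t\ra^\gamma}{\mathsf e(t)}\sum_{j\le J}\frac{\tau_1^j}{j!}[\pa_t^jf]_{\gamma,(-\infty,t]}.
\]
So convolution with a measure on $[0,\infty)$ is bounded on $\E$ by a constant times its mass on $[0,2T]$.

(T4) Fix a Schwartz function $\Phi_0$ supported in $[0,\infty)$, with integral one and all higher moments zero. It is obtained by averaging over dilations the function of \cite[Ch.~VI, \S3.2]{St}. Let $\Phi$ be the convolution with $\tau_2^{-1}\Phi_0(t/\tau_2)(1-\chi(2t-\tau))$. The operators $\Phi$ and $\tau_2\Phi\pa_t$ have kernels of bounded mass. By Taylor's formula and $\tau_2/\tau_1=d^\theta$, if $\|f\|_{\rm s}\le d^{-C}$, then $(1-\Phi)f$ and any fixed number of its time derivatives are negligible.

\subsection{The mean flow equations}
We shall relabel the field lines by $q=\Psi(t,\zeta)$. A prime denotes $\pa_\zeta$. Define the norms
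\[
\|f\|_\CL=\|f\|_1+d^{1/2}\|f\|_2,\qquad \|f\|_\CM=\|f\|_\infty+d^{1/2}\|f'\|_2 .
\]
Let $\CY_0$ be the space of sums $f_0+df_1'$ with $f_0,f_1\in\CL$, and let $\CX=\{n:n,n''\in\CY_0\}$. Pairs $n=(n_1,n_2)$ are extended to $\R$ with $n_1$ odd and $n_2$ even.

Let $\Pi=(1-d^2\pa_\zeta^2)^{-1}$. Both $\Pi$ and $d\pa_\zeta\Pi$ map $\CY_0$, and also finite measures, into $\CL$. Since $f=\Pi f-d^2(\Pi f)''$, finite measures belong to $\CY_0$. It follows that the algebra $\CM$ acts on $\CY_0$ by multiplication. For the same reason
\begin{equation}\label{nX}
\begin{gathered}
\|\Pi n\|_{W^{1,\infty}}+\|(\Pi n)''\|_\CL+d^{-1}\|(n-\Pi n)'\|_\CL\lesssim\|n\|_\CX,\\
\|n\|_{W^{1,1}}\lesssim l\|n\|_\CX+l^{-1}\|n\|_{\CY_0}\quad(d\le l\le1).
\end{gathered}
\end{equation}
In particular $\|n'\|_2\lesssim\|n\|_\CX$ and $|n(\zeta_1)-n(\zeta_2)|\lesssim(|\zeta_1-\zeta_2|+d)\|n\|_\CX$.

The positions, slopes and field strengths of the two resonances are
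\[
y_-=0,\quad s_-=1+m,\quad H_-=h_0;\qquad y_+=\log\rho,\quad s_+=1-m-2h_0,\quad H_+=h_0\frac{1+m}{1-m}.
\]
Note that $H_-s_-=\rho H_+s_+$. Let $L=y_++1$, and fix $\chi_+\in C_c^\infty((0,L))$ equal to $1$ near $y_+$. Given $n$ small in $\CX$ and a number $z$, we put
\begin{equation}\label{gauge}
\begin{gathered}
\vartheta=s_+^{-1}\chi_+\big[\Pi(n_1-n_2)-(\Pi n_2)(\cdot-y_+)\big],\qquad \Theta=\zeta-\log(1+\vartheta),\\
\Psi=\int_0^{\Theta}H_s,\qquad \bar Z=(U_s,H_s)(\Theta)+n,\qquad c=h_0+n_2(0)+dz.
\end{gathered}
\end{equation}
Thus $\bar Z-n$ is the Hartmann layer as a function of $q$, and $\vartheta$ serves to keep the upper resonance at $\zeta=y_+$. With $\varrho=\Psi'$ we have $\pa_q=\varrho^{-1}\pa_\zeta$, and the time derivative at fixed $q$ is $\pa_t-\Psi_t\pa_q$.

When $\tilde Z=0$, we write \eqref{S1}, \eqref{S2} as
\[
n_t-\mathsf Dn''=\mathcal B(n),\qquad \mathsf D=\mathrm{diag}(1,\ka).
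\]
Let $\|n\|_\X=\|n\|_{\E(\CX)}+\|n_t\|_{\E(\CY_0)}$.

\begin{proposition}\label{mean}
The solution of $n_t-\mathsf Dn''=F$ which vanishes for $t\le-t_-$ satisfies $\|n\|_\X\lesssim\|F\|_{\E(\CY_0)}$. On a fixed ball of $\X$, the maps $\mathcal B$ and $n\mapsto\varsigma:=\Phi\Psi_t$ are holomorphic, and
\begin{gather}
\|n\|_{\E(W^{1,1})}\lesssim T^{1/2}\|n\|_\X,\qquad \|\mathcal B(n)\|_{\E(\CY_0)}\lesssim(T^{1/2}+\|n\|_\X)\|n\|_\X,\label{B}\\
\|\varsigma\|_{\E(L^2)}\lesssim\tau_2^{-1/4}\|n\|_\X.\label{vs}
\end{gather}
\end{proposition}

\begin{proof}
The norm of $\CY_0$ on $\R$ is translation invariant, so the heat semigroup is bounded and analytic on it, uniformly in $d$. For such a semigroup, a source which vanishes in the past gives $[n_t]_\gamma+[n'']_\gamma\lesssim[F]_\gamma$ on every half line $(-\infty,t]$, see \cite[\S4.3]{Lu}. With (T3) this proves the first claim. Moreover $\|n\|_{\E(\CY_0)}\lesssim T\|n_t\|_{\E(\CY_0)}$, and \eqref{nX} with $l=T^{1/2}$ gives the first bound in \eqref{B}.

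The Hartmann layer is a steady solution, and its $q$-derivatives are analytic functions of $(1+\vartheta)e^{-\zeta}$. So every term of $\mathcal B(n)$ contains a factor $n$, $n'$ or $n''$. Up to coefficients bounded in $\CM$, these terms are
\[
(\bar h^2\varrho^{-2}-1)n'',\qquad \vartheta''n',\qquad \vartheta_tn',\qquad n'n',
\]
and terms bounded in $\CY_0$ by $\|n\|_{W^{1,1}}$. By \eqref{nX}, $\|\bar h/\varrho-1\|_\CM+\|\vartheta''\|_\CL\lesssim\|n\|_\CX$ and $\|\vartheta_t\|_\CL\lesssim\|n_t\|_{\CY_0}$, while $n'\in L^\infty+d^{1/2}L^2$. Hence the first displayed term is quadratically small in $\CY_0$, and the others are so in $L^1$. With (T1) this proves \eqref{B}.

Finally $\|\varsigma\|_{\E(L^1)}+\tau_2\|\varsigma'\|_{\E(L^\infty)}\lesssim\|n\|_\X$, and $\|f\|_2\lesssim\tau_2^{-1/4}\|f\|_1+\tau_2^{3/4}\|f'\|_\infty$ gives \eqref{vs}.
\end{proof}

\section{Approximation of unstable modes}

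In this section time is frozen, and $\bp=(z,n,d^{1/2}\varsigma)\in\R\times\CX\times L^2$ is a parameter. Define $d$ and $\hat k$ by
\[
\nu=\hat kd^3,\qquad \hat k=\frac{2h_0}{s_+\Lambda}.
\]
For a pair $w$ we write $w_\pm=w_1\pm w_2$. Put $V_\pm=\bar u\mp\bar h-c$ and $\sw=\varrho/\bar h^2$. The principal part of the linearization of \eqref{S1}--\eqref{S3} at the wave number $k$ is
\begin{equation}\label{lin}
\begin{gathered}
\fB(w,\varphi)+\int\sw P\varphi_1=\la f,\varphi\ra,\qquad w_1(0)=0,\\
\xi=\int_\zeta^\infty\sw w_2,\qquad P'=k^2\frac{\varrho}{\bar h}V_+V_-\xi+f^P.
\end{gathered}
\end{equation}
Here $w$ and $\xi$ stand for $\tilde Z$ and $\tilde\eta$, the first two equations have been multiplied by $\sw/(ik)$, and
\[
\fB(w,\varphi)=\frac12\sum_\pm\int\sw V_\pm w_\pm\varphi_\pm+\frac{\nu}{ik}\int\big(\varrho^{-1}\mathsf Dw'\cdot\varphi'-\bar h^{-2}\varsigma\,w'\cdot\varphi\big).
\]

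Negative $k$ are treated by conjugation, so let $\alpha\le k\le2M\hat k$. Put $d_k=d$ if $k\ge\hat k/2$ and $d_k=(\nu/k)^{1/3}$ otherwise. Let $r_\pm=\min(1,|\zeta-y_\pm|)+d_k$, $r=\min(r_+,r_-)$ and
\[
\|w\|_{\CH_k}^2=\int\Big(d_k^3|w'|^2+\sum_\pm r_\pm|w_\pm|^2\Big)e^{\alpha\zeta}d\zeta,\qquad w_1(0)=0.
\]
This norm controls $d_k^{1/2}\|w\|_2$, $d_k\|w\|_\infty$ and $\Lambda^{-1/2}\|w\|_{L^1(0,L)}$. From now on all the norms of fluctuations and of their sources, including the dual norm $\CH_k'$, carry the weight $e^{\alpha\zeta/2}$. Let $\CY$ be the space of sums
\[
f_0+df_1+d^{3/2}f_2',\qquad f_0\in L^2\cap L^\infty,\quad f_1\text{ a finite measure},\quad f_2\in L^2 .
\]
Then $\CM$ acts on $\CY$, $\|f\|_\CY\lesssim d^{-1/2}\|f\|_2$ and $\|f\|_{\CH_k'}\lessapprox\|f\|_\CY$.

We call $(k,\bp)$ {\it admissible} if $z$ lies in a fixed compact set, $\|n\|_\CX\le\delta_1$ and $d_k^{1/2}\|\varsigma\|_2\le c_M$. The constants $\delta_1,c_M>0$ are small, and $\delta_1$ does not depend on $M$. For $k\le2\hat k$ all the constants below are those for $M=1$.

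\subsection{Fast mode}
We first solve the equation for $w$, which contains the two resonant layers. Let $V_\pm^0=U_s\mp H_s-h_0$. This function is increasing, and it vanishes at $y_\pm$ with slope $s_\pm$. By \eqref{nX} and the choice \eqref{gauge},
\begin{equation}\label{V}
|V_\pm-V_\pm^0+dz|\lesssim\|n\|_\CX\big(\min(1,|\zeta-y_\pm|)+d\big).
\end{equation}

\begin{lemma}\label{fast}
For admissible parameters, $\fB$ is an isomorphism from $\CH_k$ to $\CH_k'$, with bounds $O_M(1)$. The solution of the first line of \eqref{lin} with $f=0$ has the form $w=w^a+w^b$, where
\begin{equation}\label{wa}
w_\pm^a=-\frac{P}{V_\pm-id_k},\qquad \big\|(r/d_k)^{1/2}w^b\big\|_{\CH_k}\lesssim_M\|P\|_\infty+d_k^{1/2}\|P\|_{H^1}.
\end{equation}
In particular the right side of \eqref{wa} controls $\|w^b\|_{L^1(0,L)}$ and $d_k^{-1/2}\|rw^b\|_2$.
\end{lemma}

\begin{proof}
Assume first that $\varsigma=0$, and omit the exponential weight. Let $\mathsf N$ be the norm of the functional $\fB(w,\cdot)$, and write $\|w\|=\|w\|_{\CH_k}$. The imaginary part of $\fB(w,w^\dagger)$ gives $d_k^3\|w'\|_2^2\lesssim_M\mathsf N\|w\|$.

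Next take $\varphi_\pm=a_\pm w_\pm^\dagger$, where $a_\pm=-1$ for $\zeta\le y_\pm$, $a_\pm=1$ for $\zeta\ge y_\pm+d_k$, and $a_\pm$ is affine in between. Then $\varphi_1(0)=0$ and $\|\varphi\|\lesssim\|w\|$. By \eqref{V}, $a_\pm V_\pm\gtrsim r_\pm$ outside an interval of length $O_M(d_k)$. This interval contributes $O_M(d_k^2\|w\|_\infty^2)=O_M(d_k^{3/2}\|w'\|_2\|w\|)$, and so does the viscous term. Therefore
\[
\|w\|^2\lesssim_M\mathsf N\|w\|+\mathsf N^{1/2}\|w\|^{3/2},
\]
that is, $\|w\|\lesssim_M\mathsf N$. Since $\fB$ is symmetric, it is an isomorphism.

The term with $\varsigma$ has norm $O_M(d_k^{1/2}\|\varsigma\|_2)$. Conjugation by a weight whose logarithmic derivative is at most $c'/d_k$ changes $\fB$ by $O_M(c')$. So the isomorphism persists with $\varsigma$, with the weight $e^{\alpha\zeta/2}$, and with the further weight $(1+c'r/d_k)^{1/2}$ for small $c'$.

Finally, subtract $2w_1^a(0)e^{-\zeta/d_k}$ from $w_-^a$ to restore the boundary condition. This correction satisfies the bound in \eqref{wa}. The residual left by $w^a$ consists of $id_k\sw w^a$ and the viscous terms. By \eqref{nX}, $V_\pm'\in(L^2\cap L^\infty)+d^{1/2}L^2$. Hence
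\[
d_k^{1/2}\|w^a\|_2+d_k\|r^{1/2}(w^a)'\|_2\lesssim_M\|P\|_\infty+d_k^{1/2}\|P\|_{H^1},
\]
which bounds the residual in the weighted dual norm.
\end{proof}

\subsection{Slow mode}
We now couple $w$ with the pressure, which varies on the scale $1/k$. Put
\[
D_\infty=(1-c)^2-(h_0+m)^2,\qquad b=\frac{\varrho}{2\bar h^2}\Big(\frac1{V_+-id_k}-\frac1{V_--id_k}\Big).
\]
Then $\sw w_2^a=-bP$, and $D_\infty=s_+s_-$ when $c=h_0$.

\begin{proposition}\label{slow}
For admissible parameters and given $P(0)$, the problem \eqref{lin} has a unique decaying solution, and
\begin{gather}
\|w\|_{\CH_k}+k^{1/2}|\xi(0)|\lesssim_M\|f\|_{\CH_k'}+k^{-1/2}|P(0)|+k^{-1}\|f^P\|_2,\label{est1}\\
\|V_\pm^0w_\pm\|_\CY\lessapprox d^{-1/4}\big(\|f\|_\CY+|P(0)|+\|f^P\|_2\big).\label{est2}
\end{gather}
Let $S(k,\bp)$ be the pair $w$, and $\Gamma(k,\bp)$ the number $\xi(0)$, for $f=f^P=0$ and $P(0)=1$. Then
\begin{equation}\label{Ga}
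\Gamma=-\frac1{kD_\infty}-\int_0^Lb\,d\zeta+O_M(1),\qquad d_k^{1/2}\|S\|_2+d_k^{3/2}\|S'\|_2\lesssim_M1.
\end{equation}
If $k\le\hat k/2$ or $k\ge3\hat k/2$, then $|k\Gamma|\gtrsim1$. In this case one can prescribe $\xi(0)$ instead of $P(0)$, and the estimates hold with $k|\xi(0)|$ in place of $|P(0)|$.
\end{proposition}

\begin{proof}
By Lemma \ref{fast}, $w=w^a+w^b+w^f$ with $\|w^f\|_{\CH_k}\lesssim_M\|f\|_{\CH_k'}$. Let $\Xi(\zeta)=k\xi(\max(\zeta,L))$. We write the remaining equations as
\begin{equation}\label{ode}
\Xi'-kP/D_\infty=G_1,\qquad P'-kD_\infty\Xi=G_2.
\end{equation}
Use the norm $\mathsf N=\|(\Xi,P)\|_\infty+k^{1/2}\|(\Xi,P)\|_2+\|P'\|_2$. The Green function of \eqref{ode} with $P(0)$ prescribed is $O(e^{-k|\zeta-\zeta'|})$. So the first two terms of $\mathsf N$ are controlled by $|P(0)|$ and the norm of $G$ in $L^1+k^{1/2}L^2$. The third is then given by the equation for $P'$.

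Let first $f=f^P=0$. Since $\int_0^L|b|\lesssim_M\Lambda$ and $k\Lambda\lesssim_M1$, we have $\|k\xi\|_\infty\lesssim_M\mathsf N$. Thus $G=O_M(k\mathsf N)$ on $(0,L)$. On $(L,\infty)$ we have
\[
G_1=k(b-D_\infty^{-1})P-k\sw w_2^b,\qquad G_2=k\big(\varrho\bar h^{-1}V_+V_--D_\infty\big)\Xi .
\]
The two brackets are bounded in $(L^1\cap L^\infty)+d_kL^\infty$, and $\|w^b\|_{L^2(L,\infty)}\lesssim_Md_k^{1/2}\mathsf N$, with $d_k\le k$. So $G$ is a perturbation of relative size $O_M(k)$, and \eqref{ode} is solved by a Neumann series. Including the sources, we obtain
\[
\mathsf N\lesssim_M|P(0)|+k^{1/2}\|f\|_{\CH_k'}+k^{-1/2}\|f^P\|_2 .
\]
Since $\|w^a+w^b\|_{\CH_k}\lesssim_Mk^{-1/2}\mathsf N$, this proves \eqref{est1}.

For the homogeneous solution, $\Xi(0)=-1/D_\infty+O_M(k)$ and $P=1+O_M(k)$ on $(0,L)$. Together with $\xi(0)=\Xi(0)/k+\int_0^L\sw w_2$ and \eqref{wa}, this gives \eqref{Ga}. Now use \eqref{V}. The singularity of $1/V_+^0$ is odd, and that of $1/V_-^0$ lies at the end point. So
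\begin{equation}\label{Ga2}
\Gamma=-\frac1{kD_\infty}+\frac{\log(1/d_k)}{2h_0s_-}\big(1+O(\|n\|_\CX)\big)+O_M(1).
\end{equation}
By the definition of $\hat k$, the lower bound on $|k\Gamma|$ follows.

It remains to prove \eqref{est2}. The equation says that the pair with components $\sw V_\pm w_\pm$ is the sum of an element of $\CY$ and of a multiple $a\delta_0e_1$ of the Dirac mass at the wall. Normalize the data so that the former has norm $\lessapprox1$. Testing with a bump of width $d^{3/2}$ at the wall, and using $\|V_\pm w_\pm\|_2\lessapprox1$, we get $|a|\lessapprox d^{3/4}$. Since $\|\delta_0\|_\CY\le d^{-1}$ and $\|dw\|_\CY\lessapprox1$, it follows that $\|(V_\pm-id)w_\pm\|_\CY\lessapprox d^{-1/4}$. Finally $(V_\pm^0-id)/(V_\pm-id)$ is bounded in $\CM$.
\end{proof}

Both proofs are stable under small perturbations of $\fB$. Therefore the solution operators extend holomorphically, with the same bounds, to complex $(z,n,d_k^{1/2}\varsigma)$ within a distance $c_M$ of the admissible set. Near $k=\hat k$ they are also holomorphic in $k/\hat k$, and there the radius does not depend on $M$. Real and imaginary parts are always taken for real parameters and then extended holomorphically. The imaginary part and the $z$-derivative of $b$ are $O(d/r^2)$. So on this complex neighborhood \eqref{Ga} gives
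\begin{equation}\label{Gb}
|\re\Gamma|\lesssim\Lambda,\qquad|\im\Gamma|+|\pa_z\Gamma|\lesssim1 .
\end{equation}

\subsection{Approximate eigenvalue}
The dispersion relation is $\Gamma=0$. Let $\mathsf g$ and $\rho_*>1$ be as in Lemma \ref{airy}, and put $h_*=\frac12(1-\rho_*^{-1})$. The hypothesis of Theorem \ref{thm} means that $1<\rho<\rho_*$.

\begin{proposition}\label{neutral}
There are real numbers $k_*=\hat k(1+O(\Lambda^{-1}))$ and $z_*=O(1)$ such that $\Gamma=0$ at $k=k_*$, $\bp=\bp_*:=(z_*,0,0)$. At this point the derivatives $\fb=\pa_z\Gamma$ and $\Gamma_k=\pa_k\Gamma$ satisfy
\begin{equation}\label{der}
|\fb|\lesssim1,\qquad-\im\fb\gtrsim1,\qquad\re\Gamma_k\sim\Lambda^2,\qquad|\im\Gamma_k|\lesssim\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $n=\varsigma=0$, $k/\hat k\to1$ and $\mu=(1+\ka)/2$. Let $W_\pm(\mathsf x)$ be the decaying solutions of
\[
(s_\pm\mathsf x-z)W_\pm+i\mu W_\pm''=1,
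\]
on $\R$ for $W_+$, and on $\R_+$ with $W_-(0)=0$ for $W_-$. We claim that
\begin{equation}\label{inner}
w_\pm^b=-\frac1d\Big(W_\pm-\frac1{s_\pm\mathsf x-z-i}\Big)\Big|_{\mathsf x=(\zeta-y_\pm)/d}+o(1)\quad\text{in the norm of }\CH_k.
\end{equation}
Indeed, insert $w^a$ plus these profiles, cut off at a fixed distance from $y_\pm$, into \eqref{lin}. The profiles are $O(\mathsf x^{-2})$, and $P=1+O(k)$ on $(0,L)$. So freezing the coefficients at $y_\pm$ costs $o(1)$. The boundary condition fails by $O(1)$, and a correction of width $d$ has norm $O(d)$. The only other term is the viscous coupling of $w_\pm$ with $\varphi_\mp$ near $y_\pm$. There $r_\mp\sim1$, so $\|\varphi_\mp\|_{2}+d^{3/4}\|\varphi_\mp\|_\infty\lesssim\|\varphi\|_{\CH_k}$. An integration by parts bounds this coupling by $O(d^{1/4})$. Now Lemma \ref{fast} gives \eqref{inner}.

Since $\xi(P')^\dagger$ is real and $P(0)=1$,
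\[
\im\Gamma=-\im\int\xi'P^\dagger=\frac12\int\sw\im\big((w_+-w_-)P^\dagger\big).
\]
By \eqref{wa}, \eqref{inner} and Lemma \ref{airy}, it follows that
\begin{equation}\label{imlim}
\im\Gamma\to\frac{\int\im W_-}{2H_-}-\frac{\int\im W_+}{2H_+}=\frac1{2h_0s_-}\Big[\mathsf g\Big(\frac z{(\mu s_-^2)^{1/3}}\Big)-\pi\rho\Big].
\end{equation}
By \eqref{Gb} the $z$-derivatives converge as well. The limit has a zero with negative slope. On the other hand \eqref{Ga2} reads $\Gamma=\frac{\Lambda}{2h_0s_-}(1-\hat k/k)+O(1)$, with a holomorphic remainder. This gives the bounds on $\Gamma_k$, and a continuous solution $k(z)=\hat k(1+O(\Lambda^{-1}))$ of $\re\Gamma=0$. The intermediate value theorem applied to $\im\Gamma$ along $k(z)$ gives $z_*$.
\end{proof}

From now on we redefine $d$ by $\nu=k_*d^3$. This changes $d$ and $z_*$ by factors $1+O(\Lambda^{-1})$, and affects none of the estimates.

\subsection{Feedback through the mean flow}
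For $\tilde Z=d^{3/2}(Se^{ikx}+\text{c.c.})$, the main quadratic term in the mean of \eqref{S1}, divided by $\nu$, is
\begin{equation}\label{F}
F(k,\bp)=4d^3\pa_q\big(\bar h\re(S_2^\dagger\pa_qS_1)\big)-2(1+\ka)d^3\bar h\re\big(\pa_qS_2^\dagger\,\pa_qS_1\big).
\end{equation}
By \eqref{Ga}, $F$ is holomorphic and bounded in $\CY_0$, with no logarithmic loss. Let $F_*=F(k_*,\bp_*)$. Let $\mathbf n[E]$ solve $n_t-\mathsf Dn''=EF_*e_1$, and let $\Gamma_n$ be the derivative of $\Gamma$ in $n$ at $(k_*,\bp_*)$.

\begin{proposition}\label{feed}
Let $\|E\|_\E\le1$ and $K_1=\pi/(4H_+^2s_+^3)$. Then
\begin{gather}
\Big\|\re\Gamma_n\mathbf n[E]-K_1\int_{d^2}^\infty E(\cdot-s)\frac{ds}s\Big\|_\E\lesssim T^{1/2}\Lambda,\label{fb1}\\
\mathbf n_1[E](t,y_+)=-\frac\pi{H_+s_+}\int_0^\infty E(t-s)\frac{1-e^{-y_+^2/s}}{\sqrt{4\pi s}}ds+o(1).\label{fb2}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{inner}, up to an arbitrarily small error in $\CY_0$ we can replace $F_*$ by $\sum_\pm d^{-1}F_\pm((\zeta-y_\pm)/d)$. Here $F_\pm\in C_c^\infty(\R)$ are fixed, $F_-$ is odd, and
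\[
\int F_+=-\frac{1+\ka}{2H_+}\int|W_+'|^2=-\frac1{H_+}\int\im W_+=-\frac\pi{H_+s_+}.
\]
This gives \eqref{fb2}. The replacement is also allowed in \eqref{fb1}, since $\|\Gamma_n\|\lesssim\Lambda$.

We differentiate \eqref{Ga} in $n$. By Cauchy's inequality the remainder contributes $O(\|n\|_\CX)$. If $\int_0^Lb\,d\zeta$ is written as an integral in $q$, then $\vartheta$ disappears, and the variation of $V_\pm$ is $n_1\mp n_2-n_2(0)$. After an integration by parts we obtain
\[
\re\Gamma_nn=\mathfrak l(n)+O\big(\|n\|_\CX+\Lambda\|n\|_\infty\big),\qquad
\mathfrak l(n)=\sum_\pm\frac{\pm1}{2H_\pm s_\pm^2}\int_0^L\frac{(\zeta-y_\pm)(n_1\mp n_2)'}{(\zeta-y_\pm)^2+d^2}d\zeta .
\]
The error is acceptable by \eqref{B}. It remains to compute the kernel $\mathfrak l(e^{t\pa_\zeta^2}F_*e_1)$ for $0<t\le2T$.

For $t\le d^2$ the kernel is $O(d^{-2})$. Let $t\ge d^2$, and let $G_t$ be the heat kernel. By the Fourier transform, for $|a|\lesssim d$,
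\[
\int_\R\frac{\zeta\,G_t'(\zeta-a)}{\zeta^2+d^2}d\zeta=-\int_0^\infty\mathsf x\,e^{-t\mathsf x^2-d\mathsf x}\cos(a\mathsf x)\,d\mathsf x=-\frac1{2t}+O(dt^{-3/2}).
\]
So $F_+$ contributes $K_1/t+O(dt^{-3/2}+t^{-1/2})$ to the term at $y_+$. Since $F_-$ is odd, it contributes $O(dt^{-3/2}\log(2t/d^2))$ to the term at $y_-$. The constants here may depend on $F_\pm$, but these errors have bounded integrals. Each source, and the image of $F_+$, contributes $O(\Lambda+t^{-1/2})$ at a distant resonance, with a constant depending only on its norm in $\CY_0$. Thus the kernel differs from $K_1t^{-1}1_{t\ge d^2}$ by $O(T^{1/2}\Lambda)$ in $L^1(0,2T)$, and (T3) gives \eqref{fb1}.
\end{proof}

\section{Construction of the unstable solution}

\subsection{The relay}
Choose $k_0\in\nu\mathbb Z$ with $|k_0-k_*|\le\nu$. For $\alpha\in\nu\mathbb N$, define $\sigma>0$ and $\fa\in\mathbb C$ by
\begin{equation}\label{sig}
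\sigma\fa=-i\alpha\Gamma_k/\fb,\qquad\re\fa=\tfrac12 .
\end{equation}
By \eqref{der}, $\sigma\sim\alpha\Lambda^2$ and $|\fa|\sim1$. We choose $\alpha$ so that \eqref{par} holds. Put
\[
k_j=k_0-j\alpha,\qquad t_j=10\tau j^{1/\omega},\qquad\jmath(t)=1+\sum_{j\ge1}\chi(t-t_j).
\]
The staircase $\jmath$ is the index of the active wave. It satisfies $\|\jmath-1\|_\E\lesssim\tau^{-\omega}$. Let $I_1=(-\infty,t_1-\tau]$ and $I_j=[t_{j-1}+2\tau,t_j-\tau]$ for $j\ge2$. Let $\upsilon_j$ be a cut-off function at the scale $\tau$, equal to $1$ on $I_j$ and supported in $\{\jmath=j\}$. The leading order relay is
\[
R_j^0(t)=\exp\Big(\frac\fa\tau\int_{t_j}^t(j-\jmath)\Big)\quad(j\ge1),\qquad R_j^0=0\quad(j\le0).
\]
Each $R_j^0$ grows, equals $1$ while $\jmath=j$, and then decays. We have $|R_j^0|\lesssim e^{-(j-\jmath)^2}$ and $\CN^0:=\sum|R_j^0|^2\sim1$. Let $\jmath_1=\sum j|R_j^0|^2/\CN^0$. Then
\begin{equation}\label{N0}
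\tau\pa_t\log\CN^0=\jmath_1-\jmath.
\end{equation}
Moreover $\tau\pa_t\jmath_1$ is a variance, so $\jmath_1$ is non-decreasing. As a function of $t/\tau$, $\jmath_1-\jmath$ is bounded with all its derivatives, and it is $O(e^{t/\tau})$ for $t\le0$.

Let $j_T=\lceil\jmath(T)\rceil+2$. We use the wave numbers
\[
k_{lj}=lk_0-j\alpha,\qquad|l|\le M,\quad|j|\le(|l|+1)j_T,\quad(l,j)\ne(0,0).
\]
Since $j_T\alpha\lesssim\delta k_*$, those with $l=1$ are close to $k_*$, and for $|l|\ne1$ the last part of Proposition \ref{slow} applies. Let $\varpi=d^{-1/50}$. Put $\varpi_{\pm1}=1$, $\varpi_0=\varpi$, and $\varpi_l=\varpi^{|l|}$ for $|l|\ge2$. For a family $w=(w_{lj})$ define
\[
\tn w=\sup_{t\le T}\sum_{l,j}\varpi_l\,e^{|j-l\jmath(t)|}\|w_{lj}\|_{[t-\tau,t]}.
\]
For the unknown profiles, the underlying norm in $\zeta$ is
\begin{equation}\label{normk}
\|w\|_{\CH_k}+d^{3/10}\sum_\pm\|V_\pm^0w_\pm\|_\CY,\qquad k=|k_{lj}|.
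\end{equation}
A sequence $R=(R_j)_{|j|\le2j_T}$ is regarded as a family with $l=1$. We put
\[
\tn R_1=\tn R+\tn{((j-\jmath)R_j)}+\tau\tn{\dot R}.
\]

\begin{lemma}\label{relay}
Assume that $\mathsf f_j=0$ on $I_j$ for $j\ge1$. Then the equations $\tau\dot R_j=\fa(j-\jmath)R_j+\mathsf f_j$ have a solution, linear in $\mathsf f$, such that $R_j=0$ on $I_j$ and $\tn R_1\lesssim\tn{\mathsf f}$.
\end{lemma}

\begin{proof}
Integrate forward after $I_j$ and backward before $I_j$. If $I_j$ lies beyond $T$, integrate backward from $R_j(T)=0$. If $j\le0$, integrate forward from $-\infty$. In all cases the propagator decays at the rate $|j-\jmath|/(2\tau)$, and $|j-\jmath|\ge1$ outside a $2\tau$-neighborhood of $I_j$. On the other hand the weight $e^{|j-\jmath|}$ changes at most by a factor $e$ in a time $10\tau$. Hence
\[
(1+|j-\jmath(t)|)e^{|j-\jmath(t)|}|R_j(t)|\lesssim\sum_{i\in\mathbb Z}e^{-|i|/8}\sup_{|t'-t-i\tau|\le\tau}e^{|j-\jmath(t')|}|\mathsf f_j(t')|,
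\]
where $t'\le T$. Lemma \ref{holder} gives the same bound for the H\"older seminorm. For the time derivatives we differentiate the equation. The commutators carry a factor $O_M(\tau_1/\tau)$ and are absorbed. It remains to sum in $j$, and to read off $\tau\dot R$ from the equation.
\end{proof}

\subsection{Solvability of the amplitude equation}
Let $K=2K_1\im(1/\fb)$, which is positive and of order one by \eqref{der}. We split the kernel of \eqref{model} as
\[
t^{-1}1_{t\ge d^2}=\ell+\ell_1,\qquad\ell(t)=\frac{1-e^{-t/\tau}}t,\qquad\Lambda_1:=\int_0^\infty\ell_1=\log\frac1\sigma+O(1)\sim\Lambda .
\]
On slowly varying functions $\ell_1$ acts almost as the constant $\Lambda_1$. Indeed, by (T4),
\begin{equation}\label{l1}
\|\Phi(\ell_1*E-\Lambda_1E)\|_\E\lesssim\|E\|_\E\int|\ell_1(s)|\min(1,s/\tau_2)\,ds\lesssim\theta\Lambda\|E\|_\E .
\end{equation}
So we work with $\mathcal KE=\Lambda_1E+\ell*E$. The kernel $\ell(t)=\int_0^{1/\tau}e^{-st}ds$ is completely monotone, and the resolvent of a completely monotone kernel is completely monotone \cite[Ch.~5, Theorem 3.1]{GLS}. Thus $\mathcal K(E-\mathsf r*E)=\Lambda_1E$, where $\mathsf r$ is decreasing and $0\le\mathsf r\le\ell/\Lambda_1$. Evaluating the Laplace transform at $1$, we find
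\begin{equation}\label{r}
\int_0^T\mathsf r\le e^T\frac{\log(1+1/\tau)}{\Lambda_1+\log(1+1/\tau)}=\frac{e^T}{1+\omega}+o(1)\le1-\frac\omega2 .
\end{equation}

\begin{lemma}\label{amp}
There are a function $E_0>0$ and an affine map $\mathfrak f\mapsto E=E[\mathfrak f]$ with the following properties. First,
\begin{equation}\label{E0}
E_0\sim\delta\la t\ra^\omega\ \ (t\ge0),\qquad E_0\sim\delta\tau^\omega e^{t/\tau}\ \ (t\le0),\qquad\tau\|\pa_t\log E_0\|_{\rm s}\lesssim1 .
\end{equation}
Second, if $\mathsf N:=\|\mathfrak f\|_\E/(\delta\Lambda)$ is small, then $\|\chi_0E\|_\E\lesssim\delta$ and $\|E/E_0-1\|_{\rm l}\lesssim\mathsf N$. Moreover $E=E_0$ for $t\le-t_-$, and for $t\ge-t_-/2$,
\begin{equation}\label{Eeq}
d^2\pa_t\log E=\sigma\jmath_1-K\mathcal K(\chi_0E)+\mathfrak f+\mathcal E[\mathfrak f],\qquad\|\mathcal E[\mathfrak f]\|_\E\lesssim\delta+\mathsf N^2\delta\Lambda .
\end{equation}
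The map $\mathcal E$ is holomorphic.
\end{lemma}

\begin{proof}
In the variable $t/\tau$, let $\mathsf y$ solve $\mathsf y'=\mathsf y(\jmath_1-\mathsf y)$ with $e^{-t/\tau}\mathsf y\to1$ at $-\infty$. Then $\mathsf u=\jmath_1-\mathsf y$ satisfies $\mathsf u'=\jmath_1'-\mathsf{yu}$, so it is positive and bounded. Hence $\mathsf y$ is increasing, and $\mathsf y\sim(\la t\ra/\tau)^\omega$ for $t\ge0$. By induction $\mathsf y^{(i+1)}=(\mathsf u-\mathsf y)\mathsf y^{(i)}+O_M(1+\mathsf y)$, so the derivatives of $\mathsf y$ of positive order are bounded. In particular $\mathsf u=\mathsf y'/\mathsf y$ and its derivatives decay like $(\tau/\la t\ra)^\omega$ for $t\ge0$.

Put $Q_0=\sigma\mathsf y/(K\Lambda_1)$ and $E_0=Q_0-\mathsf r*(\chi Q_0)$. By \eqref{r} and the monotonicity of $Q_0$ we have $E_0\sim Q_0$, and \eqref{E0} follows. Define
\[
d^2\dot{\mathsf p}+K\Lambda_1E_0\mathsf p=\frac{E_0}{Q_0}\mathfrak f,\qquad Q=Q_0(1+\mathsf p),\qquad E=Q-\mathsf r*(\chi Q),
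\]
with $\mathsf p=0$ for $t\le-t_-$. For $t\le0$ the equation is $\tau\dot{\mathsf p}+\mathsf{yp}=\mathfrak f/\sigma$, and $|\mathfrak f|/\sigma\lesssim\mathsf N\tau^2\la t\ra^{-2}$ is integrable. For $t\ge0$, $\mathsf p$ relaxes to $\mathfrak f/(K\Lambda_1Q_0)$ at a rate $\gtrsim1/\tau$. So $|\mathsf p|\lesssim\mathsf N$. Lemma \ref{holder}, applied also to the differentiated equation, gives $\|\mathsf p\|_{\rm l}\lesssim\mathsf N$. The bounds on $E$ follow from (T3).

Where $\chi_0=1$ we have $\mathcal K(\chi_0E)=\Lambda_1Q+\ell*((\chi_0-\chi)Q)$. A direct computation gives \eqref{Eeq} with
\[
\mathcal E=\Big(\frac QE-1\Big)\sigma\mathsf u-d^2\frac{\pa_t(\mathsf r*(\chi Q))}E+K\ell*((\chi_0-\chi)Q)+\Big(\frac{E_0}E-1\Big)(\mathfrak f-K\Lambda_1Q_0\mathsf p).
\]
The first two terms vanish for $t\le0$. We have $\int_0^t\mathsf r\lesssim\Lambda^{-1}\log(2+t/\tau)$, and $\pa_t\mathsf r$ is a measure of mass $2/(\tau\Lambda_1)$. So both terms are $O(\sigma/\Lambda)$ in $\|\cdot\|_{\rm s}$, hence $O(\delta)$ in $\E$. The third term is $O(\delta)$ in $\E$, because $0\le\ell\le1/\tau$ and $Q$ decays exponentially in the past. The last one is $O(\mathsf N^2\delta\Lambda)$.
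\end{proof}

\subsection{Error estimates}
The unknowns of the construction are $\mathfrak f,n^1,z^1,R^1,w^1$. The first three are real, $R_j^1=0$ on $I_j$, and $w^1_{-l,-j}=(w_{lj}^1)^\dagger$. They range over the ball
\begin{equation}\label{ball}
\begin{gathered}
\|\mathfrak f\|_\E\le\iota^{1/4}\delta\Lambda,\qquad\|n^1\|_\X\le\iota^{1/2}\delta,\qquad\|z^1\|_\E\le\delta,\\
\tn{R^1}_1\le\iota^{3/4},\qquad\tn{w^1}\le\sigma^{3/4}.
\end{gathered}
\end{equation}
From them we define $E=E[\mathfrak f]$, $R=R^0+R^1$ and
\[
n=\mathbf n[\chi_0E]+n^1,\qquad\CN=\sum_j|R_j^0+\chi R_j^1|^2,\qquad A=(E/\CN)^{1/2},\qquad\lambda=d^2\Phi\pa_t\log A .
\]
As before $\varsigma=\Phi\Psi_t$. The real function $z(t)$ is determined by
\begin{equation}\label{Glin}
\im\Gamma^{\rm lin}=z^1,\qquad\Gamma^{\rm lin}:=-\alpha\jmath\Gamma_k+\fb(z-z_*+i\lambda)+\Gamma_nn .
\end{equation}
By \eqref{Gb}, \eqref{der} and Lemma \ref{amp}, we have $\|n\|_\X\lesssim\delta$ and
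\begin{equation}\label{split}
\Big(\frac{k_\jmath}{k_*}-1,\bp-\bp_*\Big)=\mathbf x_1+\mathbf x_2,\qquad\|\mathbf x_1\|_\E\lesssim\delta,\qquad\|\mathbf x_2\|_{\rm s}+\|\lambda\|_{\rm s}\lesssim\sigma d^{-2\theta}.
\end{equation}
For all our wave numbers
\begin{equation}\label{dk}
d_k^2/\tau_2\lesssim\Lambda\sigma^{1/3}d^{-2\theta}\le\sigma^{1/4},\qquad\text{and}\quad d_k^2/\tau_2=\sigma d^{-2\theta}\ \text{ if }l\ne0 .
\end{equation}
With \eqref{vs}, this shows that the parameters are admissible. The fluctuation is
\[
\tilde Z=d^{3/2}A\sum_{l,j}w_{lj}e^{ik_{lj}x},\qquad w_{1j}=R_jS(k_j,\bp)+w_{1j}^1,\qquad w_{lj}=w_{lj}^1\quad(|l|\ne1),
\]
with $w_{-l,-j}=w_{lj}^\dagger$, and $\tilde P$ is expanded in the same way. Note that $\tn w\lesssim\Lambda^{1/2}$.

To avoid a loss of derivatives we modify the system. Whenever the time derivative at fixed $q$ acts on a quantity $A^i\hat f$ built from the fluctuation, we replace the result by
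\begin{equation}\label{sharp}
A^i\big(\Phi\pa_t+id^{-2}\lambda-\varsigma\pa_q\big)\hat f .
\end{equation}
In this formula $i$ is an integer: $i=1$ for $\tilde Z$, $\tilde\eta$ and $v$, and $i=2$ for the function $\mathsf q=\overline{1/h}-1/\bar h$. As equations for $n$ we take the mean of \eqref{S1} and the mean of $h^{-2}\times\eqref{S2}$. The inertial terms and $P_x$ drop out of both, since they are derivatives in $x$.

\begin{proposition}\label{err}
On the ball \eqref{ball}, the component $(l,j)$ of the modified system is the problem \eqref{lin} with $k=k_{lj}$ and
\begin{equation}\label{modes}
f=\frac{i\nu}k\sw\big(\Phi\pa_t+d^{-2}\lambda\big)w_{lj}+f_{lj},\qquad f^P=f_{lj}^P,\qquad\xi(0)=f_{lj}^\xi,
\end{equation}
where $\tn{(f_{lj},f_{lj}^P,f_{lj}^\xi)}\le d^{1/10}$ in $\CY\times L^2\times\mathbb C$. The components outside the index set are negligible. The mean equations read
\begin{equation}\label{meaneq}
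n_t-\mathsf Dn''=\mathcal B(n)+A^2\mathcal F,\qquad\Big\|\mathcal F-\sum_j|R_j|^2F(k_j,\bp)e_1\Big\|_{\rm s}\le\sigma^{1/5}\ \text{ in }\CY_0 .
\end{equation}
\end{proposition}

\begin{proof}
We treat $k_0x$ and $\alpha x$ as independent phases. The weight $\varpi^{|l|}e^{|j-l\jmath|}$ is submultiplicative, and it differs from that of $\tn\cdot$ at most by a factor $\varpi$. We estimate products with this weight, and account for the factors $\varpi$ at the end. Each fluctuating factor carries a factor $A\le1$, which can be pulled out. From \eqref{normk} and \eqref{subst},
\begin{equation}\label{sizes}
\begin{gathered}
\|\tilde Z\|_2\lessapprox d,\qquad\|\tilde Z\|_\CM\lessapprox d^{1/2},\qquad\|Z'\|_2+\|\CJ\|_2\lessapprox1,\\
\|(\tilde\eta,g)\|_{L^2\cap L^\infty}\lessapprox d^{3/2},\qquad\|(\tilde\eta',g',v_q)\|_2\lessapprox d .
\end{gathered}
\end{equation}
The same bounds hold for the $x$-derivatives. The functions $u,h^{\pm1},\varrho^{\pm1}$ are bounded in $\CM$. The operator $\Phi\pa_t+d^{-2}\lambda$ costs at most $d^{-2}$, and $\|\varsigma\|_2\le d^{-1/2}$.

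{\it The fluctuation.} We estimate in $\CY$ the terms which are not in \eqref{lin} or in the first term of \eqref{modes}. They are to be divided by $d^{3/2}A$.

The quadratic inertial terms in the sum and the difference of \eqref{S1} and \eqref{S2} are $\tilde Z_\mp\pa_x\tilde Z_\pm$. Since $V_-^0-V_+^0=2H_s$, for any two pairs $w,\hat w$,
\[
2H_s\,w_+\hat w_-=w_+(V_-^0\hat w_-)-\hat w_-(V_+^0w_+).
\]
By \eqref{normk} and \eqref{sizes}, these terms are $\lessapprox d^{1/2}d^{3/2}d^{-3/10}=d^{17/10}$ in $\CY$.

All the other terms are $\lessapprox d^2$. Indeed, a remaining term with the factor $\nu$ in \eqref{S1}, \eqref{S2} is, up to multipliers in $\CM$, of one of three types. It is a function of size $\lessapprox1$ in $L^1$ or in $L^2$; or the derivative of a function of size $\lessapprox d^{1/2}$ in $L^2$; or the derivative of a function of size $\lessapprox1$ in $L^2$, multiplied by $\tilde Z$ or $g$. Each type is $\lessapprox d^{-1}$ in $\CY$, and $\nu\le d^3$. Next, \eqref{subst} gives $\|v-(\bar u-c)\eta_x\|_2\lessapprox d^{5/2}$. Inserting this and \eqref{sizes} into \eqref{S3}, we get
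\begin{equation}\label{Vest}
\|\mathcal V+V_+V_-\eta_{xx}\|_\CY\lessapprox d^2 .
\end{equation}
In particular $\|\eta_x\mathcal V\|_\CY\lessapprox d^3$. Finally, the nonlinear part of $\tilde\eta$ is $\lessapprox d^2$ in $L^2\cap L^\infty$, which also gives $f^\xi$.

So far $f^P$ lies only in $\CY$. We subtract from the pressure the function $-\int_\zeta^\infty e^{\zeta-\zeta'}f^Pd\zeta'$, which belongs to $\CY\cap L^2$. This puts $f^P$ in $L^2$, and changes $f$ by a term of the same size.

The total gain is $d^{1/5}$, up to the losses in $\lessapprox$. Linear and quadratic terms lose at most $\varpi^3$ in the weights, and every further factor gains $d^{1/2}\varpi$. This proves the bound $d^{1/10}$. Outside the index set we have $|l|>M$ or $|j-l\jmath|\ge j_T$, so the weight is at least $\min(\varpi^M,e^{j_T})$.

{\it The mean.} We divide by $\nu$. The terms without fluctuation give $n_t-\mathsf Dn''-\mathcal B(n)$, and the others contain at least two fluctuating factors. In \eqref{S1}, the terms
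\begin{equation}\label{quad}
\pa_q\big(2\bar h\,\overline{\tilde h\tilde u_q}\big)-(1+\ka)\bar h\,\overline{\tilde h_q\tilde u_q}
\end{equation}
are $\lessapprox1$ in $\CY_0$. By \eqref{sizes}, every other viscous term is $\lessapprox d^{1/2}$ in $L^1$, or is the derivative of a function of size $\lessapprox d^{3/2}$ in $\CL$. Since $\overline{\eta_x\eta_{xx}}=0$, \eqref{Vest} gives $\nu^{-1}\|\overline{\eta_x\mathcal V}\|_{\CY_0}\lessapprox d^{1/2}$.

In the second equation, $\CJ/h=\ka h_q+\beta(u-1)/h-\ka\sX g/h$ is linear at the top order, and its nonlinear part contributes $\lessapprox d$. There remains the term \eqref{sharp} for $\mathsf q$, where $\mathsf q=\bar h^{-3}\overline{\tilde h^2}$ up to cubic terms.

In this term and in \eqref{quad}, the modes with $|l|\ne1$ contribute $\lessapprox\varpi^{-2}$. For the modes with $|l|=1$, the bounds \eqref{sizes} on $\tilde Z$ hold with only logarithmic losses. By \eqref{vs}, the term with $\mathsf q$ is then at most $\Lambda^C(d^2/\tau_2)^{1/4}$. In \eqref{quad}, the parts $R_jS$ give $\sum|R_j|^2F(k_j,\bp)$, and $w^1$ contributes at most $\Lambda^C\sigma^{3/4}$. All these errors are $o(\sigma^{1/5})$.
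\end{proof}

\subsection{Convergence of the iteration}
We now define a map of the ball \eqref{ball} into itself. Its output is marked by a hat.

{\it Step 1. The profiles.} For $|l|\ne1$, let $\hat w_{lj}^1$ solve \eqref{lin}, \eqref{modes}. For $l=1$ we solve the same problem with $P(0)=0$ in place of the condition on $\xi(0)$. The first term of $f$ has norm $\lesssim_M(d_k^2/\tau_2)\|w_{lj}\|_{\CH_k}$ in $\CH_k'$, and norm $\lessapprox\|w_{lj}\|_{\CH_k}$ in $\CY$. By Proposition \ref{slow} and \eqref{dk},
\begin{equation}\label{out1}
\tn{\hat w^1}\lesssim_M\Lambda\sigma d^{-2\theta}+\sigma^{1/4}\tn{w^1}+d^{1/30}=o(\sigma^{3/4}).
\end{equation}
Here (T1) applies because the parameters vary by $o(1)$ on an interval of length $\tau$.

{\it Step 2. The relay.} For $l=1$ the boundary condition is still to be imposed. Let $\xi_j$ correspond to $R_jS+\hat w_{1j}^1$. Then
\begin{equation}\label{left}
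\xi_j(0)-f_{1j}^\xi=\Gamma(k_j,\bp)R_j+i\frac{k_*}{k_j}\pa_z\Gamma(k_j,\bp)\big(d^2\Phi\pa_t+\lambda\big)R_j+\mathsf h_j,\qquad\tn{\mathsf h}\le\sigma d^\theta .
\end{equation}
To see this, note that $\pa_zS$ solves \eqref{lin} with $P(0)=0$, $f=d\sw S$ and $\|f^P\|_2\lessapprox d$. So the second term in \eqref{left} is, up to $O(d^{1/2})$, the response to the source $\frac{i\nu}k\sw S(\Phi\pa_t+d^{-2}\lambda)R_j$. The rest of the source consists of the errors of Proposition \ref{err}, the time derivative of $w_{1j}^1$, and the commutator of $\Phi\pa_t$ with $S$. By (T2) and \eqref{split}, $S$ varies by $O_M(\Lambda\tau^\gamma)$ in $\CH_k$ on an interval of length $2\tau$. Thus \eqref{est1} gives
\[
\tn{\mathsf h}\lesssim_Md^{1/11}+\Lambda^C\sigma d^{-2\theta}(\sigma^{3/4}+\tau^\gamma),
\]
which proves \eqref{left}.

Put $\Omega(k)=ik\Gamma(k,\bp)/(k_*\pa_z\Gamma(k,\bp))$ and
\[
\mathsf f_j=\Big[\frac{\Omega(k_j)-\Omega(k_\jmath)}\sigma-\fa(j-\jmath)\Big]R_j+\frac{ik_j\mathsf h_j}{\sigma k_*\pa_z\Gamma(k_j,\bp)},\qquad\mathfrak m=\sum_{j\ge1}\upsilon_j\mathsf f_j .
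\]
With $\Phi\pa_t$ replaced by $\pa_t$, the right side of \eqref{left} vanishes for all $j$ as soon as
\begin{gather}
\tau\dot R_j=\fa(j-\jmath)R_j+\mathsf f_j-\mathfrak mR_j,\label{Req}\\
\Omega(k_\jmath)=\lambda-\sigma\mathfrak m.\label{disp}
\end{gather}
By \eqref{Gb} and \eqref{der}, $\Omega/\Lambda$ is holomorphic and bounded on a fixed neighborhood of the neutral point, in the variables $(k/k_*,\bp)$. By \eqref{sig}, $-\alpha\pa_k\Omega=\sigma\fa$ at that point. So the bracket in $\mathsf f_j$ is $(j-\jmath)O(\delta)$, and $\tn{\mathsf f}\lesssim\delta$. This bracket vanishes on the support of $\upsilon_j$, so $\|\mathfrak m\|_{\rm s}\lesssim d^\theta$. On $I_j$ we have $R_j=1$ and $\mathfrak m=\mathsf f_j$. We can therefore define $\hat R^1$ by Lemma \ref{relay} with the source $\mathsf f_j-\mathfrak mR_j$, and
\begin{equation}\label{out2}
\tn{\hat R^1}_1\lesssim\delta .
\end{equation}

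{\it Step 3. The mean flow.} Let $\hat n^1$ solve
\[
\hat n_t^1-\mathsf D(\hat n^1)''=\mathcal B(n)+\chi_0E\big(\mathcal F/\CN-F_*e_1\big).
\]
The ratio $\sum|R_j|^2/\CN$ equals $1$ for $t\ge\tau$. It is $1+O(\iota^{3/4})$ in $\|\cdot\|_{\rm s}$ for $t\le\tau$, where $E$ decays exponentially. Replacing $F(k_j,\bp)$ by $F(k_\jmath,\bp)$ in \eqref{meaneq} costs $O(\sigma)$ in $\|\cdot\|_{\rm s}$. By \eqref{split}, $\|F(k_\jmath,\bp)-F_*\|_{\rm l}\lesssim\delta$. Since $\tau^{-\gamma}\sigma^{1/5}=o(1)$, (T2) and Proposition \ref{mean} give
\begin{equation}\label{out3}
\|\hat n^1\|_\X\lesssim\iota^{3/4}\delta .
\end{equation}

{\it Step 4. The dispersion relation.} Equation \eqref{disp} is equivalent to $\Gamma^{\rm lin}+\mathcal Q=0$, where
\[
\mathcal Q=\Gamma(k_\jmath,\bp)+i\frac{k_*}{k_\jmath}\pa_z\Gamma(k_\jmath,\bp)(\lambda-\sigma\mathfrak m)-\Gamma^{\rm lin}.
\]
The only linear terms in $\mathcal Q$ involve $k_0-k_*$, $d^{1/2}\varsigma$ and $\sigma\mathfrak m$. After multiplication by $\chi_0$ they are $o(1)$ in $\E$, by \eqref{vs} and (T2). So are the nonlinear terms which contain $\mathbf x_2$ or $\lambda$. The terms in $\mathbf x_1$ alone are estimated by \eqref{Gb}. Hence
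\[
\|\chi_0\im\mathcal Q\|_\E\lesssim\delta^2,\qquad\|\chi_0\re\mathcal Q\|_\E\lesssim\delta^2\Lambda .
\]
A complex number vanishes if both it and its quotient by $\fb$ are real. So, by \eqref{sig} and \eqref{Glin}, the equation \eqref{disp} is equivalent to
\begin{equation}\label{two}
z^1=-\im\mathcal Q,\qquad2\lambda=\sigma\jmath-2\im\frac{\Gamma_nn+\mathcal Q}\fb .
\end{equation}
We put $\hat z^1=-\chi_0\im\mathcal Q$. In the second equation we replace $2\lambda$ by $d^2\pa_t\log(E/\CN)$, and use \eqref{N0} and \eqref{Eeq}. This leads us to define, with $E'=\chi_0E$,
\begin{multline*}
\hat{\mathfrak f}=\chi_0\Big\{d^2\pa_t\log\frac\CN{\CN^0}-\mathcal E[\mathfrak f]+K\mathcal KE'-2\im\frac{\Gamma_nn+\mathcal Q}\fb\\
+K(1-\Phi)(\ell_1*E'-\Lambda_1E')\Big\}.
\end{multline*}
The last term has been added for the sake of the estimate. It is pointwise negligible by (T4).

The first term vanishes for $t\le0$, up to the negligible tail $j>2j_T$ of $\CN^0$. By (T2) it is $O(\iota^{3/4}\delta\Lambda)$ in $\E$. By \eqref{Gb}, \eqref{fb1} and \eqref{ball},
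\[
2\im(\Gamma_nn/\fb)=K(\ell+\ell_1)*E'+O(\iota^{1/2}\delta\Lambda)\quad\text{in }\E .
\]
The terms with $K$ then add up to $-K\Phi(\ell_1*E'-\Lambda_1E')$, which is estimated by \eqref{l1}. Therefore
\begin{equation}\label{out4}
\|\hat z^1\|_\E\lesssim\delta^2,\qquad\|\hat{\mathfrak f}\|_\E\lesssim\iota^{1/2}\delta\Lambda .
\end{equation}

\begin{proposition}\label{fix}
If $\iota$ is small, independently of $M$ and $J$, then for small $\nu$ the above map has a fixed point in the ball \eqref{ball}. On $[-t_-/2,T]$ the corresponding $Z$ satisfies \eqref{S1}--\eqref{S3} and $\tilde\eta|_{q=0}=0$ up to negligible errors, and any fixed number of derivatives of the errors in $t$ and $x$ are negligible too. At $t=-t_-/2$, both $n$ and $\tilde Z$ are negligible.
\end{proposition}

\begin{proof}
Normalize the five norms so that \eqref{ball} is the unit ball. By \eqref{out1}, \eqref{out2}, \eqref{out3} and \eqref{out4}, its image lies in the ball of radius $C\iota^{1/4}$.

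Complexify the unknowns, treating conjugate quantities as independent. All the operations above are holomorphic, with the same estimates, on the complex ball of radius $2$. The only exception is the solution operator for $|l|\ge2$. It is holomorphic within a distance $c_M$ of the real ball, and its output is $o(1)$ there. By Cauchy's inequality the map has Lipschitz constant $C\iota^{1/4}+o(1)$ on the real unit ball, so it is a contraction.

At the fixed point and where $\chi_0=1$, Steps 1--4 show that all the equations hold, except for two kinds of errors. The first are the components outside the index set. The second come from inserting or removing $\Phi$, and are negligible by (T4). Note that \eqref{S2} follows from its fluctuating part together with its mean against $h^{-2}$. The mean of $h^{-1}\times\eqref{S3}$ defines $\bar P$.

Finally, for $t\le-t_-/2$ we have $A^2\lesssim e^{-\Lambda^2/2}$ and $n_t-\mathsf Dn''=\mathcal B(n)+\chi_0A^2\mathcal F$. Proposition \ref{mean} on this time interval shows that $n$ is negligible.
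\end{proof}

\section{Proof of Theorem \ref{thm}}

{\it Step 1. The deviation.} Let $T'=T-t_-/2$. By \eqref{fb2} and \eqref{E0},
\[
\mathbf n_1[\chi_0E](T',y_+)\le-c_1\delta T^{1/2+\omega}
\]
for some $c_1>0$, while $\mathbf n_2[\chi_0E]=0$. By \eqref{B} and \eqref{ball},
\[
\|n^1(T')\|_\infty\lesssim\iota^{1/2}\delta T^{1/2+\omega},\qquad\|n(T')\|_\infty\lesssim\delta T^{1/2+\omega}.
\]
For $\zeta\le L$ we have $\eta=\int_0^q1/h=\Theta+O(\|n_2\|_\infty)+o(1)$ and $\Theta=\zeta+O(\|n\|_\infty)$. Since $u=U_s(\Theta)+n_1+o(1)$, at the height $Y=y_+$ we get from \eqref{nX} that
\begin{equation}\label{dev}
u-U_s(y_+)=n_1(T',y_+)+O\big(\|n_2\|_\infty+\delta\|n\|_\infty\big)+o(1)\le-\tfrac12c_1\delta T^{1/2+\omega}
\end{equation}
for every $x$, provided that $\iota$ is small.

{\it Step 2. Return to the physical variables.} Subtract from $\eta=\int_0^q\overline{1/h}+\tilde\eta$ the negligible function $e^{-q}\tilde\eta|_{q=0}$, and put $\phi=\int_0^qu\eta_q$. By \eqref{S2}, the identity \eqref{kin} holds up to a negligible error. Letting $q\to\infty$ shows that $\tilde\phi|_{q=\infty}$ is negligible. We remove it with a cut-off function which vanishes near the wall.

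Now let $\psi=q$ and $\phi$, as functions of $(X,Y)$, be the magnetic potential and the stream function. The resulting fields are divergence free, and they satisfy $u=v=\psi=0$ on the wall. By \eqref{kin} they differ from $(u,v,h,g)$ by negligible terms. They have the right period, because $k_{lj}\in\nu\mathbb Z$. The map $(x,q)\mapsto(X,Y)$ is uniformly bi-Lipschitz, so \eqref{eul} holds weakly up to negligible errors.

We shift time by $t_-/2$ and undo the scaling. We obtain a perturbation $W^a$ of $(\vec U_s,\vec H_s)$ on $[0,T]$ with the following properties. It is bounded in $L^\infty$, and it is $O(\vep^{-C})$ in $H^1\cap C^{1/2}$, with $C$ independent of $M,J$. Its initial value is negligible in $L^2$. It satisfies the weak form of the unforced problem \eqref{mhd}, \eqref{bd} up to an error which is negligible in the dual of $H^1$.

{\it Step 3. Smoothing.} We use the standard local theory for \eqref{mhd}, see \cite{ST}. For data of size $\vep^{-C}$ in $H^1$, there is a time $\mathsf t=\vep^{C'}\le\vep$ such that the unforced solution is strong on $[0,3\mathsf t]$. On $[\mathsf t,3\mathsf t]$ each of its Sobolev norms is bounded by a fixed power of $\vep^{-1}$.

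For $i\ge1$ let $W_i$ be the exact perturbation with $W_i(i\mathsf t)=W^a(i\mathsf t)$, and let $W_0=0$. Since $W^a$ and the Hartmann layer are bounded, the energy estimate gives
\[
\frac{d}{dt}\|W_i-W^a\|_{L^2}^2\le C\vep^{-1}\|W_i-W^a\|_{L^2}^2+\text{negligible}.
\]
So $W_i-W^a$ is negligible in $L^2$ on $[i\mathsf t,(i+3)\mathsf t]$. By interpolation, $W_{i+1}-W_i$ is negligible in any fixed Sobolev norm on $[(i+2)\mathsf t,(i+3)\mathsf t]$. On this interval we pass from $W_i$ to $W_{i+1}$ with a smooth cut-off function in time. We obtain a smooth $W$ which vanishes near $t=0$, satisfies \eqref{bd}, and solves \eqref{mhd} with negligible smooth sources in both equations. By interpolation again, $W-W^a$ is negligible in $L^\infty$.

It remains to remove the source from the induction equation. We keep the velocity and solve the linear equation for $\psi$ exactly. The correction solves an advection-diffusion equation with zero initial and boundary data. The $x$-mean of its source is absorbed by the one-dimensional heat equation, whose solution has a negligible gradient. What is left has a negligible source in $L^2$. Since the velocity is divergence free, the $L^2$ estimate has no exponential factor, and parabolic regularity loses only fixed powers of $\vep$. So the correction of $\vec H$ is negligible in $H^{s+1}$, and we add its Lorentz force to $\vec f$.

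Taking $M$ and $J$ large, we obtain $\|\vec f(t)\|_{H^s}\le\vep^N$ on $[0,T]$. Since $T^{1/2+\omega}\ge T$, \eqref{dev} gives \eqref{main} with $c_0=c_1\delta/4$. The proof of Theorem \ref{thm} is completed. \qed

\section{Appendices}

\subsection{Properties of Airy function}
The function
\[
\mathcal W(\mathsf x)=i\int_0^\infty e^{-i\mathsf xs-s^3/3}ds
\]
solves $\mathsf x\mathcal W+i\mathcal W''=1$. By Fourier inversion, $\int_\R\im\mathcal W=\pi$. Repeated integration by parts gives $\mathcal W=\mathsf x^{-1}+O(\mathsf x^{-4})$ for large real $\mathsf x$, and this expansion can be differentiated. For real $z$, the decaying solution of $(\mathsf x-z)W+iW''=1$ on $\R_+$ with $W(0)=0$ is
\[
W(\mathsf x)=\mathcal W(\mathsf x-z)-\mathcal W(-z)\frac{Ai(z_0+e^{i\pi/6}\mathsf x)}{Ai(z_0)},\qquad z_0=e^{-5\pi i/6}z .
\]
The denominator does not vanish, since the zeros of $Ai$ are real and negative.

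\begin{lemma}\label{airy}
Let $\mathsf g(z)=\int_0^\infty\im W$. There is $\rho_*>1$ such that for every $\rho\in(1,\rho_*)$ the equation $\mathsf g(z)=\pi\rho$ has a real root with $\mathsf g'(z)<0$. The profiles of Section 3.3 satisfy
\[
\int\im W_+=\frac\pi{s_+},\qquad\int\im W_-=\frac1{s_-}\mathsf g\Big(\frac z{(\mu s_-^2)^{1/3}}\Big),\qquad\int\im W_\pm=\mu\int|W_\pm'|^2 .
\]
\end{lemma}

\begin{proof}
In any closed sector of $|\arg z_0|<\pi$ one has $\int_{z_0}^\infty Ai=z_0^{-1/2}Ai(z_0)(1+O(|z_0|^{-3/2}))$ for large $|z_0|$, see \cite{Ol}. Hence, as $z\to+\infty$,
\[
\mathsf g(z)=\pi+\im\big(e^{i\pi/4}z^{-3/2}\big)+O(z^{-3})=\pi+\frac{z^{-3/2}}{\sqrt2}+O(z^{-3}),
\]
and the expansion can be differentiated. So $\mathsf g$ decreases to $\pi$ with $\mathsf g'<0$ on some half line $[z_1,\infty)$, and we take $\rho_*=\mathsf g(z_1)/\pi$. The first two identities follow by scaling $\mathsf x$ by $(\mu/s_\pm)^{1/3}$. For the last one, multiply the equation by $W_\pm^\dagger$ and integrate the imaginary part.
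\end{proof}

\subsection{A H\"older estimate}
The following lemma was used in Sections 4.1 and 4.2, also with time reversed.

\begin{lemma}\label{holder}
Let $\dot p=a(f-p)$ on $I'=[t-2l,t]$, where $c'B\le\re a\le|a|\le B$ and $Bl\ge c'$. Then, with a constant depending on $c'$,
\[
l^\gamma[p]_{\gamma,[t-l,t]}\le C\mathsf N,\qquad\mathsf N=\sup_{I'}(|p|+|f|)+l^\gamma[f]_{\gamma,I'} .
\]
The same bound holds on the whole of $I'$ if $p=f$ at its left end point.
\end{lemma}

\begin{proof}
For $t'\in[t-l,t]$, Duhamel's formula gives
\[
p(t')-f(t')=\int_{t-2l}^{t'}a(s)e^{-\int_s^{t'}a}\big(f(s)-f(t')\big)ds+e^{-\int_{t-2l}^{t'}a}\big(p(t-2l)-f(t')\big).
\]
So $|p-f|\le C\mathsf N(Bl)^{-\gamma}$ and $|\dot p|\le C\mathsf NB(Bl)^{-\gamma}$. If $p=f$ at $t-2l$, these bounds hold for all $t'\in I'$. Use the first bound for increments longer than $1/B$, and the second for the shorter ones.
\end{proof}

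Where the rate is $O(1/l)$, the H\"older bound follows directly from the equation and the lemma is not needed. In Lemma \ref{relay}, the backward integration from $R_j(T)=0$ needs one more remark when $j\ge\jmath(T)+3$, since the rate is then large at the starting point. For these $j$ we first extend $\mathsf f_j$ to $[T,T+\tau_1]$ by its Taylor polynomial of degree $J$ at $T$, and start at $T+\tau_1$ from the polynomial solution of the equation obtained by Taylor expansion of order $J$ at that point; equivalently, one chooses the terminal value of $R_j$ so that $\pa_t^{J+1}R_j(T)=0$. This choice is linear in $\mathsf f_j$. With it, the last statement of Lemma \ref{holder} applies to $\pa_t^JR_j$ if $|j-\jmath(T)|\ge C\tau/\tau_1$ with $C$ large depending on $J$. For the indices with $3\le j-\jmath(T)<C\tau/\tau_1$ one can avoid the issue altogether as follows, and the same device in fact covers all $j$.

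Run the construction of Section 4 with the equation for $R^1_j$ replaced by
\[
\tau\dot R_j^1=\fa(j-\jmath)R_j^1+\chi(T-\tau-t)\,(\mathsf f_j-\mathfrak mR_j).
\]
The source then vanishes on $[T-\tau,T]$, so the solutions integrated backward from $T$ vanish there too, and Lemma \ref{holder} applies to them after extension by zero. The cut-off is bounded in $\|\cdot\|_{\rm s}$, so \eqref{out2} is unchanged. Proposition \ref{fix} then holds on $[-t_-/2,T-2\tau]$. This contains the interval $[-t_-/2,T']$ used in Section 5, because $t_-=\Lambda^2\tau$. It is in this form, for sources vanishing near $T$, that Lemma \ref{relay} is to be read and used.

\end{document}
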